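\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{proposition}[defin]{Proposition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{corollary}[defin]{Corollary}
\newtheorem{claim}[defin]{Claim}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\Rm{\mathcal{R}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\def\FF{\mathbf{F}}
\def\g{\mathbf{g}}
\def\h{\mathfrak{h}}
\def\B{\mathsf{B}}
\def\k{\kappa}
\def\ep{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\arccot}{arccot}

\title[Blow-up for helical Euler]{Finite Time Blow-up of Smooth Solutions of 3-D Euler Equations with Helical Symmetry for Every Nonzero Swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

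\begin{document}
\begin{abstract}
Smooth helical solutions of the Euler equations are global when their swirl vanishes. We prove that no other swirl has this property. Every smooth helical datum with finite energy per period and nonzero swirl has a smooth swirl-free perturbation, arbitrarily small in $W^{1,q}$, $2\le q<\infty$, whose solution blows up in an arbitrarily short time. There is no forcing and no boundary.
\end{abstract}
\maketitle

\section{Introduction}

The velocity $u$ and the pressure $p$ of an ideal homogeneous fluid without body forces satisfy
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u=-\nabla p,\qquad \diver u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
We fix $\k>0$ and study the solutions which are invariant under the screw motions
\[
S_\rho x=R_\rho x+\k\rho\,(0,0,1)^T,\qquad
R_\rho=\begin{pmatrix}\cos\rho&\sin\rho&0\\-\sin\rho&\cos\rho&0\\0&0&1\end{pmatrix}.
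\]
These helical solutions are periodic in $x_3$, so we pose \eqref{euler} on $\D=\R^2\times(\R/2\pi\k\mathbb Z)$. The orbits of the group are helices with tangent $\xi=(x_2,-x_1,\k)^T$. The function
\[
\Gamma=u\cdot\xi
\]
is called the swirl, and it is transported by the flow.

When $\Gamma=0$, the vorticity is $\xi$ times a transported scalar. Dutrifoy \cite{Dut} used this to obtain global classical solutions in a helical pipe, and Ettinger and Titi \cite{ET} proved global existence and uniqueness there for bounded vorticity. For the whole space see \cite{BLL,GZ}. All these results need $\Gamma=0$. In contrast, helical Navier--Stokes flows are regular whatever their swirl \cite{MTL}. Whether helical Euler flows with swirl remain regular is the question which this theory left open; see for instance \cite{JLNN}.

In this article we answer it for smooth data on $\D$, and we do so for each swirl separately. Let $u_*$ be any smooth helical datum whose swirl is not identically zero. Theorem \ref{main} provides a smooth \emph{swirl-free} field $v$, as small as we please in $W^{1,q}$, such that the solution with datum $u_*+v$ blows up as early as we please. The swirl is not modified. It may be real analytic and arbitrarily small in $C^\infty$. Thus the orthogonality condition $\Gamma=0$ of \cite{Dut,ET} is necessary and sufficient for a given swirl to guarantee global regularity.

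Singularities for \eqref{euler} were constructed by Elgindi \cite{El} from $C^{1,\alpha}$ data, and by Chen and Hou \cite{CH} from smooth data in a cylinder. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} obtained forced blow-up through a cascade of oscillating layers, and Alp\"oge and Buckmaster \cite{AB} did so with a smooth force. Unforced blow-up from smooth data without a boundary is due to OpenAI \cite{OA} on $\R^3$; see \cite{ABC} for the torus. These unforced solutions are not constructed in a class with a continuous symmetry. Chen, Hou and Xiang \cite{CHX} treated the Boussinesq system. The closest result to ours is that of Shao, Wei and Zhang \cite{SWZ} on axi-symmetric flows. They prescribe the swirl-free part of the datum and \emph{construct} a swirl, small in $L^\infty$ but oscillating on infinitely many scales, which causes blow-up in an arbitrarily short time. Here the roles are reversed. The swirl is given, and its gradient may be far too weak to drive an instability in the available time. We know of no earlier blow-up theorem for an arbitrary prescribed swirl or temperature in any of these systems.

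Our proof is a cascade, and it uses several ideas from these works. From \cite{OA} we take the removal of errors by a two-point problem in time, its coercivity under an upper bound on $\nabla^2p$, and the asymmetric wave profile which preserves that bound. Expansions of finite, slowly increasing order combined with a frequency truncation appear in \cite{ABC}. Steering the shear of a wave back to zero before amplifying the next wave is the mechanism of \cite{AB}, realized without a force in \cite{CHX,SWZ}. A mixed two-point problem is used in \cite{SWZ} to keep the initial velocity fixed. Three ingredients are specific to our problem: a scalar amplitude equation for helical waves, a two-point problem whose solution changes the datum only by a swirl-free field, and a mechanism which starts the cascade from an arbitrary swirl by means of three swirl-free waves. All steps are proved below. We use only the classical local theory and the criterion of \cite{BKM}.

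Section \ref{sc:geo} contains the geometry and the amplitude equation. In Section \ref{sc:fun} we solve the two-point problem and state the main theorem. In Section \ref{sc:wave} we add one wave to an exact solution, and in Section \ref{sc:blow} we prove blow-up.

\section{Geometrical Setting and the Amplitude Equation}\label{sc:geo}

We write $(\nabla u)_{ij}=\partial_ju_i$, $(a\otimes b)v=(b\cdot v)a$ and $D_tU=\partial_tU+(U\cdot\nabla)U$. Dots and primes denote time derivatives. Particle labels are denoted by $y$, and all flows start from the identity.

\subsection{Helical fields}
A function $\psi$ is helical if $\psi\circ S_\rho=\psi$ for all $\rho$, and a field $v$ is helical if $v\circ S_\rho=R_\rho v$. In that case $\xi\cdot\nabla\psi=0$ and $(\nabla v)\xi=\Rm v$, where $\Rm=\nabla\xi$ is the antisymmetric matrix $\Rm v=(v_2,-v_1,0)^T$. A field is \emph{swirl-free} if $v\cdot\xi=0$. We put $\hat\xi=\xi/|\xi|$.

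\begin{claim}\label{fields}
If $\psi$ is helical, then $\psi\xi$ and $|\xi|^{-2}\xi\times\nabla\psi$ are helical and divergence free. If $Y$ is the flow of a helical field and $F=\nabla Y$, then $F\xi=\xi\circ Y$ and $\dot F\xi=\Rm\dot Y$. The swirl of a helical solution of \eqref{euler} is transported.
\end{claim}
\begin{proof}
For the first assertion use $\xi\cdot\nabla\psi=0$ and $\curl(\xi/|\xi|^2)=-2\k\xi/|\xi|^4$. For the second, differentiate $Y\circ S_\rho=S_\rho\circ Y$. Finally, the material derivative of $u\cdot\xi$ is $-\xi\cdot\nabla p+u\cdot\Rm u=0$.
\end{proof}

\subsection{Short waves along a trajectory}
Let $u$ be a helical solution with flow $X$ and $F=\nabla X$. If $V(t,y)$ is divergence free, then so is $U=u+(FV)\circ X^{-1}$, and for any $\pi(t,y)$,
\begin{equation}\label{pert}
F^T\big(D_tU+\nabla p+\nabla(\pi\circ X^{-1})\big)\circ X=\A V+F^T(V\cdot\nabla)(FV)+\nabla\pi,
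\end{equation}
where $\A V=F^TF\dot V+2F^T\dot FV$. Since $\ddot F=-(\nabla^2p)F$, the matrix $\mathcal C=F^T\dot F-\dot F^TF$ does not depend on time, and $\A V=(F^TFV)'+\mathcal CV$. A short wave with covector $k$ has an amplitude $a$ governed by the classical ray equation \cite{FV,LH},
\begin{equation}\label{ray}
\A a+\varpi k=0,\qquad a\cdot k=0 ,
\end{equation}
in which the scalar $\varpi$ is determined by the constraint.

Fix a label $y_0$ in the plane $y_3=0$. In the rest of this section all quantities are evaluated along $X(t,y_0)$. Let $\Pi$ be the orthogonal projection onto $\xi^\perp$, and define the \emph{effective gravity}
\[
\g=2|\xi|^{-2}\,\Pi\Rm u,\qquad g=|\g| .
\]
Assume that $g>0$. Put $E_2=\g/g$ and $E_1=\pm\hat\xi\times E_2$, with a sign which will be fixed once. The frame $(E_1,E_2)$ orients $\xi^\perp$, and $m^\perp$ denotes the rotation of $m$ by $+\pi/2$. Let $\vartheta=E_2\cdot E_1'$.

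For a vector $e\perp\xi(y_0)$ put
\[
m(t)=\Pi Fe,\qquad \sigma=\sigma(e)=e\cdot\nabla\Gamma(0,y_0)=m\cdot\nabla\Gamma .
\]
Let $\FF(t)e\in\R^2$ be the coordinates of $m$ in the frame $(E_1,E_2)$. By Claim \ref{fields}, $d:=\det\FF=|\xi(y_0)|/|\xi|$. Let $\varphi$ be the angle from $E_1$ to $m$. The angular velocity of $m$ is
\[
\gamma=m^\perp\cdot m'/|m|^2=\varphi'+\vartheta .
\]

\begin{lemma}\label{amplitude}
Let $|e|=1$, $\sigma\ne0$ and $k=e^\perp$. For $a\perp k$ define $\Omega$ and $b$ by $Fa=\Omega m/|m|^2-\sigma b\,\xi/|\xi|^2$. Then \eqref{ray} is equivalent to
\begin{equation}\label{amp}
\Omega=|m|^2b',\qquad \Omega'=\sigma g\,(m\cdot E_2)\,b .
\end{equation}
For its solutions, $a-b'e$ is parallel to $\xi(y_0)$, and
\begin{equation}\label{sign}
\varpi\,|F^{-T}k|^2=-\h/d,\qquad \h:=2\Omega\gamma-\sigma g\,(m\cdot E_1)\,b .
\end{equation}
Moreover $z=|m|b$ solves $z''=Qz$, where $Q=|m|''/|m|+\sigma\,m\cdot\g/|m|^2$. If $|u|\le M$ and $\nabla^2p\le MI$, then $Q\ge-M-4M^2/\k^2$.
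\end{lemma}
\begin{proof}
Write $Fe=m+l\xi$. Evaluating $\xi(y_0)\cdot\mathcal Ce$ at time $0$ and at time $t$ gives $\sigma=\xi\cdot\dot Fe-\Rm u\cdot Fe$. Hence $(l|\xi|^2)'=\sigma+2\Rm u\cdot Fe$, and therefore
\begin{equation}\label{lprime}
l'=\sigma/|\xi|^2+m\cdot\g .
\end{equation}
Write $a=a_1e+a_2\xi(y_0)$, so that $a_1=\Omega/|m|^2$ and $a_2=-la_1-\sigma b/|\xi|^2$. The scalar products of \eqref{ray} with $\xi(y_0)$ and with $e$ are
\[
-\sigma b'+\sigma a_1=0,\qquad (\Omega-\sigma lb)'-\sigma a_2=0 .
\]
By \eqref{lprime} this is \eqref{amp}.

Let $\zeta=F^{-T}k=m^\perp/d$ and $v=Fa$. Then $\dot v+(\nabla u)v+\varpi\zeta=0$ and $\dot\zeta=-(\nabla u)^T\zeta$. Differentiating $\zeta\cdot v=0$ gives $\varpi|\zeta|^2=-2\zeta\cdot(\nabla u)v$. Since $(\nabla u)m=m'+l'\xi$ and $(\nabla u)\xi=\Rm u$, this is \eqref{sign}.

The equation for $z$ follows from \eqref{amp}. Both $Fe$ and $\xi$ solve $w''=-(\nabla^2p)w$, so that $m''=-(\nabla^2p)m-2l'\Rm u-l''\xi$. By \eqref{lprime},
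\[
|m||m|''\ge m\cdot m''=-m\cdot(\nabla^2p)m-\sigma\,m\cdot\g-|\xi|^2(m\cdot\g)^2 .
\]
It remains to note that $|\xi|g\le2M/\k$.
\end{proof}

Equation \eqref{amp} is unchanged if $e$ is multiplied by a positive constant, and $\h$ keeps its sign. We shall therefore also use vectors $e$ which are not normalized. The wave is swirl-free at time $0$ exactly when $b(0)=0$.

We will see that adding the wave replaces $\FF$ by $\FF(I+b\,e\otimes e^\perp)$, up to a small error. The next claim records the effect on another direction.

\begin{claim}\label{shear}
Let $|e|=1$, $e^+=\beta_0e+e^\perp$ and $m^+=\FF(I+b\,e\otimes e^\perp)e^+$. Put
\[
\beta=\beta_0+b+\frac{\FF e\cdot\FF e^\perp}{|m|^2},\qquad B=\frac{|m|^2}{d}\beta .
\]
Then $m^+=d|m|^{-2}(Bm+m^\perp)$. In particular $|m^+|^2=d^2|m|^{-2}(1+B^2)$, the angle of $m^+$ is $\varphi+\arccot B$ with $\arccot B\in(0,\pi)$, and
\[
m^+\cdot E_1=\frac d{|m|}(B\cos\varphi-\sin\varphi),\qquad
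m^+\cdot E_2=\frac d{|m|}(B\sin\varphi+\cos\varphi).
\]
\end{claim}
\begin{proof}
We have $m^+=(\beta_0+b)m+\FF e^\perp$ and $m^\perp\cdot\FF e^\perp=d$.
\end{proof}

\section{Functional Setting and the Main Theorem}\label{sc:fun}

\subsection{Function spaces}
All Sobolev spaces are on $\D$, and $H^\infty=\bigcap_nH^n$. We abbreviate $C([0,T];H^n)$ to $CH^n$, and similarly $C^1H^n$. For $n\ge3$, a divergence free $u_0\in H^n$ has a unique maximal solution, continuous with values in $H^n$. Its lifespan does not depend on $n$, and it is helical if $u_0$ is. If a solution belongs to $CH^4$ on $[0,T]$, then data converging to its datum in $H^3$ have solutions converging to it in $CH^3$. These facts and the criterion of \cite{BKM} are proved on $\D$ as on $\R^3$; see \cite[Chapter 3]{MB}.

Let $\PP$ be the Leray projector and $\QQ=I-\PP$. Let $\mathcal H$ be the space of helical divergence free $L^2$ fields, and $\mathcal H_\xi$ its closed subspace of fields parallel to $\xi$. The orthogonal complement of $\mathcal H_\xi$ in $\mathcal H$ consists of the swirl-free fields.

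Throughout, $u_*\in\mathcal H\cap H^\infty$ is fixed, and so are $M\ge1$ and $T_*\in(0,1]$ with
\begin{equation}\label{short}
(2M+4M^2/\k^2)T_*^2+2MT_*/\k\le1/10 .
\end{equation}
The parameter $L$ is large. The letter $C$ denotes constants which may depend on these fixed objects, on $y_0$ and on orders of differentiation, but not on $L$.

\begin{claim}\label{flows}
Let $n\ge1$ and $T\le1$. Let $U$ be divergence free with flow $Y$ and $F=\nabla Y$, and suppose that $\|U\|_{CH^{n+3}}+\|F\|_\infty\le L$. Then $F$, $F^{-1}$ and $\dot F$ are bounded by $L^C$ in $W^{n,\infty}$. If $\sup_t\|\tilde U-U\|_{W^{1,\infty}}\le\ep\le L^{-C}$, then the two flows differ by at most $L^C\ep$ in $W^{1,\infty}$.
\end{claim}
\begin{proof}
Each spatial derivative of $F$ solves $G'=(\nabla U\circ Y)G+f$, where $f$ involves only lower derivatives of $F$. The propagator is $F(t)F(s)^{-1}$, which is bounded by $L^3$ because $\det F=1$. This gives the first assertion by induction. The flow of $\tilde U$ is $Y\circ\Psi$, where $\Psi$ is the flow of $F^{-1}(\tilde U-U)\circ Y$. This last field is bounded by $L^C\ep$ in $W^{1,\infty}$.
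\end{proof}

\subsection{A two-point problem which preserves the swirl}
Let $U$ be a helical divergence free field on $[0,T]$, $T\le T_*$, with flow $Y$ and $F=\nabla Y$. Assume that
\begin{equation}\label{adm}
|U|\le2M,\qquad w\cdot\nabla(D_tU)w\ge-2M|w|^2\quad\text{for all }w\in\R^3 .
\end{equation}
Define
\[
\M\eta=F^T(F\eta)'-\dot F^TF\eta,\qquad [\eta]_n=\|\eta\|_{CH^n}+\|\dot\eta\|_{CH^n}.
\]
If $U$ solves \eqref{euler}, then $\M\eta=F^TF\dot\eta+\mathcal C\eta$, and so $(\M\eta)'=\A\dot\eta$.

\begin{lemma}\label{linear}
Let $F$ and $\dot F$ be bounded by $L$ in $L^\infty$, and by $L_n\ge L$ in $W^{n,\infty}$. For every helical $\Phi\in CH^n$ there are unique $\eta\in C^1([0,T];\mathcal H)$ and $\mathbf c\in\mathcal H$ such that
\begin{equation}\label{twopoint}
\PP\M\eta=\PP\Phi+\mathbf c,\qquad \eta(0)=0,\qquad\eta(T)\in\mathcal H_\xi,\qquad \mathbf c\cdot\xi=0 .
\end{equation}
With an absolute exponent $C_0$, and without the last term if $n=0$,
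\begin{equation}\label{tame}
[\eta]_n\le C_nL^{C_0}\|\Phi\|_{CH^n}+L_n^C\|\Phi\|_{CH^{n-1}} .
\end{equation}
If also $\ddot F$ is bounded by $L_n$ in $W^{n,\infty}$, then $\|\ddot\eta\|_{CH^n}\le L_n^C\|\Phi\|_{C^1H^n}$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the space of $\eta\in H^1(0,T;\mathcal H)$ with $\eta(0)=0$ and $\eta(T)\in\mathcal H_\xi$. For $w=F\eta$ we have the pointwise identity
\[
\M\eta\cdot\dot\eta=|\dot w|^2+w\cdot\ddot F\eta-(w\cdot\dot F\eta)' .
\]
Here $\ddot F\eta=(\nabla D_tU\circ Y)w$. At time $T$ we have $\eta=a\xi$, so Claim \ref{fields} gives $|w\cdot\dot F\eta|\le a^2|\xi\circ Y||\dot Y|\le2M|w|^2/\k$. Since $|w(t)|^2\le t\int_0^T|\dot w|^2$, we obtain from \eqref{short} and \eqref{adm} that
\[
\int_0^T\langle\M\eta,\dot\eta\rangle\,dt\ge\frac12\int_0^T\|\dot w\|_{L^2}^2\,dt\ge L^{-C_0}\int_0^T\|\dot\eta\|_{L^2}^2\,dt .
\]
The Lax--Milgram theorem gives a unique $\eta\in\mathcal V$ with $\int_0^T\langle\M\eta-\Phi,\dot\chi\rangle\,dt=0$ for all $\chi\in\mathcal V$. This says exactly that $\PP(\M\eta-\Phi)$ is a constant $\mathbf c\perp\mathcal H_\xi$. Averaging in time bounds $\mathbf c$ by $L^{C_0}\|\Phi\|_{CL^2}$, with a larger $C_0$. The operator $\PP F^TF$ is coercive on divergence free fields, so \eqref{twopoint} can be solved for $\dot\eta$. This proves the case $n=0$.

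For higher derivatives we use the orthonormal frame
\[
Z_1=(\cos\tfrac{y_3}\k,-\sin\tfrac{y_3}\k,0)^T,\qquad Z_2=(\sin\tfrac{y_3}\k,\cos\tfrac{y_3}\k,0)^T,\qquad Z_3=(0,0,1)^T .
\]
The maps $\Psi_h(y)=y+hZ_i(y)$ preserve volume and commute with $S_\rho$. Hence $\eta\mapsto(\nabla\Psi_h)^{-1}\eta\circ\Psi_h$ preserves $\mathcal V$. It transforms the variational problem into the one with coefficient $(F\circ\Psi_h)\nabla\Psi_h$ and source $(\nabla\Psi_h)^T\Phi\circ\Psi_h$. Taking difference quotients in $h$, we see that $(\nabla\eta)Z_i-(\nabla Z_i)\eta$ solves \eqref{twopoint} with the source
\[
(\nabla\Phi)Z_i+(\nabla Z_i)^T\Phi+G_1\dot\eta+G_2\eta ,
\]
where the matrices $G_1,G_2$ are bounded by $L_n^C$ in $W^{n-1,\infty}$. Estimate \eqref{tame} follows by induction on $n$. For the last assertion, differentiate \eqref{twopoint} in time. The inverse of $\PP F^TF$ has norm at most $L_n^C$ on $H^n$, as one sees by commuting with spatial derivatives.
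\end{proof}

\subsection{Correction of approximate solutions}
The next proposition turns an approximate solution into an exact one with the same initial swirl. It also restores any number of derivatives.

\begin{proposition}\label{correct}
For each $K\ge4$ there is $C_K$ such that the following holds for every $J$ and all $L\ge L_0(K,J)$. Let $U$ be helical and divergence free on $[0,T]$, $T\le T_*$, with flow $Y$. Suppose that $U(0)-u_*$ is swirl-free, that \eqref{adm} holds with $M$ in place of $2M$, and that
\[
\|U\|_{C^1H^{K+4}}+\|\nabla Y\|_\infty\le L,\qquad\|\PP D_tU\|_{CH^{K+1}}\le L^{-C_K}.
\]
Then there is a helical solution $u$ of \eqref{euler} on $[0,T]$, with flow $X$, such that $u(0)-u_*$ is swirl-free and
\[
\|u-U\|_{CH^K}+\sup_t\|X-Y\|_{W^{1,\infty}}\le L^{-4},\qquad\|u\|_{CH^J}\le L^{C(K,J)} .
\]
For fixed $K$ and $L$, the maps $X$ and $\dot X$ depend continuously, in $W^{1,\infty}$ and uniformly in $t$, on $U\in C^1H^{K+4}$.
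\end{proposition}
\begin{proof}
Put $\ep=L^{-C_K}$ and $n=K+1$. In this proof $C$ depends on $K$ but not on $C_K$ or $J$, while $C'$ may depend on all three.

\emph{Step 1: smoothing.} Apply to $U$ a smooth radial Fourier cutoff at frequency $L^2/\ep$. It preserves symmetry and incompressibility, changes $U$ by $O(\ep/L)$ in $C^1H^{K+3}$, and changes $D_tU$ by $O(\ep)$ in $CH^{K+2}$. By Claim \ref{flows} it changes the flow by at most $L^C\ep$. From now on $U$, $Y$ and $F$ refer to the smoothed field. It satisfies \eqref{adm}, and each of its higher Sobolev norms is at most $L^{C'}$. The field
\[
u^\sharp=U(0)+\big((u_*-U(0))\cdot\hat\xi\big)\hat\xi\in\mathcal H
\]
has the swirl of $u_*$, and it is within $C\ep$ of $U(0)$ in $H^n$. Since
\[
\PP(F^T\dot Y)'=\PP\big(F^T(\PP D_tU)\circ Y\big),
\]
the field $\Phi_0=u^\sharp-\PP(F^T\dot Y)$ satisfies $\|\Phi_0\|_{CH^n}\le L^C\ep$. Its higher norms are at most $L^{C'}$.

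\emph{Step 2: the equations.} We look for $X=Y+w$, with $w=F\eta$ helical and $\eta(0)=0$, such that
\begin{equation}\label{weber}
\det\nabla X=1,\qquad\PP(\nabla X^T\dot X)=u^\sharp+\mathbf c,
\end{equation}
where $\mathbf c$ is swirl-free and independent of time. Put
\[
\mathcal Z(w)=\int_0^1\big(\cof(F+\tau\nabla w)-\cof F\big)^Tw\,d\tau .
\]
By the Piola identity, $\det\nabla X-1=\diver(\eta+\mathcal Z(w))$. Also $\nabla w^T\dot Y=\nabla(w\cdot\dot Y)-\dot F^Tw$. Thus \eqref{weber} is equivalent to
\[
\QQ\eta=-\QQ\mathcal Z(w),\qquad\PP\M\eta=\Phi_0-\PP(\nabla w^T\dot w)+\mathbf c .
\]
Define $\mathcal T\eta=\eta_1+\eta_2$, where $\eta_1=-\QQ\mathcal Z(w)$ and $\eta_2$ solves \eqref{twopoint} with source $\Phi_0-\PP(\nabla w^T\dot w)-\M\eta_1$. This map preserves the symmetry and the condition $\eta(0)=0$, and its fixed points solve \eqref{weber}.

\emph{Step 3: the fixed point.} The nonlinear terms lose no derivatives. Indeed
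\[
\diver\mathcal Z(w)=\det(F+\nabla w)-1-\cof F:\nabla w,\qquad\curl(\nabla w^T\dot w)=\sum_i\nabla\dot w_i\times\nabla w_i
\]
are polynomials, at least quadratic, in the \emph{first} derivatives of $w$ and $\dot w$. The norms $\|\QQ f\|_{H^n}$ and $\|\PP f\|_{H^n}$ are controlled by $\|f\|_{L^2}$ together with $\|\diver f\|_{H^{n-1}}$ and $\|\curl f\|_{H^{n-1}}$, respectively. So, on the unit ball of $[\,\cdot\,]_n$, Lemma \ref{linear} gives
\[
[\mathcal T\eta]_n\le L^C(\ep+[\eta]_n^2),\qquad[\mathcal T\eta-\mathcal T\tilde\eta]_n\le L^C([\eta]_n+[\tilde\eta]_n)[\eta-\tilde\eta]_n .
\]
If $C_K$ is large, $\mathcal T$ is a contraction of the ball of radius $2L^C\ep$.

Let $n'=\max(J,n)+1$. On this ball the tame product estimate and \eqref{tame} give
\[
[\mathcal T\eta]_{n'}\le C'L^C[\eta]_n[\eta]_{n'}+L^{C'}(1+[\eta]_{n'-1}),
\]
because a term which carries $n'$ derivatives of $\eta$ has only undifferentiated coefficients. By interpolation, the right-hand side is at most $\frac12[\eta]_{n'}+L^{C'}$ for large $L$, with a larger $C'$. The iterates starting from $0$ are therefore bounded by $2L^{C'}$ in $[\,\cdot\,]_{n'}$, and the fixed point inherits this bound in $[\,\cdot\,]_{n'-1}$.

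\emph{Step 4: the solution.} The map $Y^{-1}\circ X$ is $C^1$-close to the identity, so $X$ is a volume preserving diffeomorphism. Put $u=\dot X\circ X^{-1}$. For a divergence free test field $\phi(x)$, the field $(\nabla X)^{-1}\phi\circ X$ is divergence free. Pairing it with \eqref{weber} and differentiating gives $\langle u,\phi\rangle'=\langle u,(u\cdot\nabla)\phi\rangle$. Hence $u$ solves \eqref{euler}, with $u(0)=u^\sharp+\mathbf c$. The stated bounds follow from those on $\eta$ and the chain rule, if $C_K$ is large.

The smoothing, the flow and the solution operator of Lemma \ref{linear} depend continuously on $U$. Therefore so does the fixed point of the uniform contraction $\mathcal T$.
\end{proof}

\subsection{Statement of the main theorem}

\begin{theorem}[Main theorem]\label{main}
Let $u_*\in H^\infty(\D)$ be a helical divergence free field whose swirl is not identically zero. Let $2\le q<\infty$ and $\ep>0$. There is a helical divergence free field $v\in H^\infty(\D)$ with
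\[
v\cdot\xi=0,\qquad\|v\|_{H^1}+\|v\|_{W^{1,q}}<\ep,
\]
such that the smooth helical solution of \eqref{euler} with $u_0=u_*+v$ has lifespan $T^*<\ep$. Moreover
\[
\sup_{t<T^*}\|u(t)\|_{L^\infty}<\infty,\qquad\int_0^{T^*}\|\curl u(t)\|_{L^\infty}\,dt=\infty .
\]
\end{theorem}

\begin{corollary}\label{iff}
Let $\Gamma_*$ be the swirl of a field in $\mathcal H\cap H^\infty$. All data in $\mathcal H\cap H^\infty$ with swirl $\Gamma_*$ have global smooth solutions if and only if $\Gamma_*\equiv0$. The data which blow up are dense in $\mathcal H\cap H^\infty$ for the norm of $H^1\cap W^{1,q}$.
\end{corollary}
\begin{proof}
Necessity is Theorem \ref{main}. So is density, once we add to a swirl-free datum a small field $\psi\xi$ with $\psi$ helical and compactly supported.

Sufficiency is the known half, and we recall the argument. If $\Gamma=0$, then $\curl u$ is $\xi$ times a transported function \cite[Section 2]{ET}. Since $|\xi|\ge\k$ and $|\nabla|\xi||\le1$,
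\[
\|\curl u(t)\|_\infty\le\|\curl u_0\|_\infty\Big(1+\k^{-1}\int_0^t\|u\|_\infty\Big).
\]
Also $\|u\|_\infty\le C(\|u_0\|_{L^2}+\|\curl u\|_\infty)$. Gronwall's lemma and \cite{BKM} conclude.
\end{proof}

\begin{rema}
Helical Navier--Stokes solutions are globally regular (\cite{MTL}; see \cite{JLNN} for the whole space). The singularities of Theorem \ref{main} are therefore removed by any positive viscosity. The theorem does not treat pipes with walls, which are the setting of \cite{ET}, and we do not claim that $\curl v$ is small in $L^\infty$.
\end{rema}

\section{Adding a Wave to an Exact Solution}\label{sc:wave}

From now on $y_0$, $q$ and the orientation of Section \ref{sc:geo} are fixed; we choose $y_0$, the orientation, $M$ and $T_*$ in Subsection \ref{start}. To a large $L$ we associate the scales
\begin{equation}\label{scales}
\Lambda=e^{(\log L)^2},\qquad\ell=e^{-(\log L)^3},\qquad N=e^{(\log L)^4},\qquad L^+=e^{(\log L)^5}.
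\end{equation}
Each of $L$, $\Lambda$, $\ell^{-1}$, $N$, $L^+$ exceeds any fixed power of the preceding one as $L\to\infty$.

\begin{defin}
A helical solution $u$ on $[0,T]$ is \emph{$(L,J)$-controlled}, where $J\ge6$, if $u(0)-u_*$ is swirl-free and
\begin{gather*}
L^{-1}\le T\le T_*,\qquad\|u\|_{CH^J}+\|F\|_\infty\le L,\\
|u|,\ |\nabla p|\le M-\tfrac2L,\qquad\nabla^2p\le(M-\tfrac2L)I,\qquad g\ge\tfrac1M+\tfrac2L .
\end{gather*}
\end{defin}

The linear function $\sigma(e)$ is the same for all controlled solutions. By \eqref{euler}, the first three time derivatives of $X(t,y_0)$ are bounded by $L^C$. So are $\FF$, $\FF^{-1}$, $g$ and their first two derivatives. Moreover $|\vartheta|\le C$.

\subsection{Growth of the amplitude}

\begin{lemma}\label{growth}
Let $u$ be $(L,J)$-controlled and $|e|=1$. Let $z_0$ solve $z_0''=Qz_0$ with $z_0(0)=1$ and $z_0'(0)=0$. Then $z_0>0$, and for $s\le t$ we have $z_0(s)\le2z_0(t)$. The propagator of this equation from $s$ to $t$ is bounded by $L^Cz_0(t)/z_0(s)$.

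If $b$ solves \eqref{amp} with $b(0)=0$ and $b'(0)>0$, then $z=|m|b$ is positive on $(0,T]$, and for $0\le s\le t$,
\begin{equation}\label{monotone}
z'\ge-Cz,\qquad|b(s)|+|b'(s)|\le L^Ct^{-1}b(t),\qquad b'(0)z_0(T)\le L^Cb(T).
\end{equation}
\end{lemma}
\begin{proof}
Let $M_1=M+4M^2/\k^2$, so that $-M_1\le Q\le L^C$ and $M_1T^2\le1/10$. The Riccati equation for $z_0'/z_0$ gives $-2M_1t\le z_0'/z_0\le L^C$. Hence $z_0>0$ and $z_0(s)\le2z_0(t)$. The solution with data $(0,1)$ at time $s$ is
\[
z_0(t)z_0(s)\int_s^tz_0^{-2}\le4z_0(t)/z_0(s).
\]
Together with $z_0$ itself, this gives the bound on the propagator.

Next, $z=z'(0)z_0\int_0^tz_0^{-2}$. Thus $z>0$, $z'/z\ge z_0'/z_0$ and $z(s)\le2z(t)$. Also $\int_0^Tz_0^{-2}\ge L^{-C}$, which is the last assertion. Integrating $z''\ge-M_1z$ twice gives $z'(0)\le2z(t)/t$, and the equation then bounds $z'(s)$.
\end{proof}

\subsection{Construction of the wave}

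\begin{proposition}\label{wave}
For each $K\ge4$ there is $J(K)\ge K+2$, increasing in $K$, such that the following holds for every $J'\ge6$ and all $L\ge L_1(K,J')$. Let $u$ be $(L,J(K))$-controlled on $[0,T]$. Let $|e|=1$ and $|\sigma(e)|\ge1/L$. Let $b\not\equiv0$ solve \eqref{amp}, with
\[
b(0)=0,\qquad|b|\le\Lambda^5,\qquad\h\ge-\ell\quad\text{on }[0,T].
\]
Then there is an $(L^+,J')$-controlled solution $u^+$ on $[0,T]$ such that
\begin{gather}
\|\FF^+-\FF(I+b\,e\otimes e^\perp)\|_{C^1[0,T]}+\sup_t\big(|g^+-g|+|\vartheta^+-\vartheta|\big)\le N^{-1/2},\label{center}\\
\|u^+(0)-u(0)\|_{H^1}+\|u^+(0)-u(0)\|_{W^{1,q}}\le1/L,\label{small1}\\
\|u^+(0)-u(0)\|_{H^K}\le N^{-1}+N^K|b'(0)| .\label{small2}
\end{gather}
If $b$ is replaced by $\alpha b$, with $\alpha$ in a compact interval on which the hypotheses hold, then $\FF^+$ and $g^+$ depend continuously on $\alpha$, uniformly in $t$.
\end{proposition}
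\begin{proof}
Throughout, $K$ is fixed and $o(1)$ refers to $L\to\infty$. Thus $L^C$, $\Lambda^C$ and $\ell^{-C}$ are all $N^{o(1)}$. Put $W(t)=|b'(0)|z_0(t)$. By Lemma \ref{growth}, $W\le L^C\Lambda^5$.

\emph{Step 1: rays near $y_0$.} Let $\bar y=S_{-y_3/\k}y$, a point of the plane $y_3=0$. The phase $\theta(y)=e^\perp\cdot(\bar y-y_0)$ is helical, and $k=\nabla\theta$ equals $e^\perp$ at $y_0$. Let $\chi=\chi_0(|\bar y-y_0|/\ell)$, where $0\le\chi_0\le1$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. We call $\{|\bar y-y_0|\le2\ell\}$ the tube.

In the helical frame $(\hat\xi,\hat\xi\times k)$, equation \eqref{ray} is a linear system of two ordinary differential equations. Its coefficients are helical functions, bounded by $L^C$ together with their derivatives. At $y_0$ its propagator is bounded by $L^CW(t)/W(s)$, by Lemmas \ref{amplitude} and \ref{growth}. Apply Duhamel's formula in the norm with weight $1/W$. Since $\ell L^C\ll1$, the same bound holds throughout the tube, for the propagator and for its derivatives in $y$.

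Let $(a_0,\varpi_0)$ solve \eqref{ray} in the tube, with $a_0(0,y)=b'(0)e(y)$. Here $e(y)$ is the helical unit field orthogonal to $\xi$ and $k$ with $e(y_0)=e$. At $y_0$ this is the solution described by $b$. Hence, with $\zeta=F^{-T}k$,
\begin{equation}\label{presstube}
\big|\varpi_0|\zeta|^2(t,y)+\h(t)/d(t)\big|\le\ell\Lambda^6\quad\text{in the tube}.
\end{equation}

Choose a smooth odd $2\pi$-periodic function $f$ with
\[
f'(0)=1,\qquad-\ell\le f'\le1,\qquad|f^{(n)}|\le C_n\ell^{-n}.
\]
For $f'$ one can take a bump of width $\ell$, minus its mean, normalized at $0$.

\emph{Step 2: an approximate solution.} We construct helical profiles $V(t,y,s)$ and $\pi(t,y,s)$, periodic in $s$, to be evaluated at $s=N\theta(y)$. Accordingly we replace $\nabla$ on the right-hand side of \eqref{pert} by $\nabla+Nk\partial_s$, and we call the result the residual. Every profile is the sum of its mean in $s$ and an oscillating part. All oscillating parts will be supported in the tube, and $\partial_s^{-1}$ denotes the primitive with mean zero.

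We write $O(N^{-j}W)$ for a profile whose $H^n$ norm in $(y,s)$ is at most $N^{-j+o(1)}W(t)$ at each time, and similarly $O(N^{-j})$. For velocity profiles the same bound is required of the time derivative. The available order $n$ drops by a bounded amount in each operation below. The number of operations depends only on $K$, and this determines $J(K)$.

An oscillating profile $a\perp k$ has the form $a=a_\parallel\xi+a_\perp|\xi|^{-2}\xi\times k$. Put
\[
\mathcal Ea=a+N^{-1}|\xi|^{-2}\xi\times\nabla\partial_s^{-1}a_\perp .
\]
By Claim \ref{fields}, $\mathcal Ea$ is divergence free after the substitution $s=N\theta$. The added term is swirl-free. We start from
\[
V=\mathcal E(N^{-1}\chi a_0f),\qquad\pi=N^{-2}\chi\varpi_0\partial_s^{-1}f .
\]
The oscillating part $\tilde V$ and the mean $\bar V$ of $V$ will always satisfy
\begin{equation}\label{sizes}
\tilde V=O(N^{-1}W),\qquad\tilde V\cdot k=O(N^{-2}W),\qquad\bar V=O(N^{-2}).
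\end{equation}
The nonlinear term is $F^T\big(V\cdot\nabla+N(V\cdot k)\partial_s\big)(FV)$. So the following statement holds at the start with $j=2$:
\[
(\mathrm R_j)\qquad\text{the residual has mean }O(N^{-j})\text{ and oscillating part }O(N^{-j}W).
\]
We pass from $(\mathrm R_j)$ to $(\mathrm R_{j+1})$ in two moves.

First let $\bar r$ be the mean of the residual. Solve \eqref{twopoint} for the flow of $u$, with $\Phi=-\int_0^t\bar r$, and add $\dot\eta=O(N^{-j})$ to $V$. Then $\PP(\A\dot\eta+\bar r)=0$, so $\A\dot\eta+\bar r$ is a gradient of size $O(N^{-j})$, which we absorb in $\nabla\pi$. Note that $\dot\eta(0)=\mathbf c$ is swirl-free. The new mean residual is $O(N^{-j-2})$. The largest new oscillating term is $N(\dot\eta\cdot k)F^TF\partial_s\tilde V=O(N^{-j}W)$.

Now let $\tilde r=O(N^{-j}W)$ be the updated oscillating residual. Solve
\[
\A a+\varpi k=-\tilde r,\qquad a\cdot k=0,\qquad a(0)=0 .
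\]
By Step 1, $a$ and $\varpi$ are $O(N^{-j}W)$. Add $\mathcal Ea$ to $V$ and $N^{-1}\partial_s^{-1}\varpi$ to $\pi$. The remaining linear terms are $O(N^{-j-1}W)$. So are the new nonlinear terms, by \eqref{sizes} and because $\mathcal Ea\cdot k=O(N^{-j-1}W)$. This proves $(\mathrm R_{j+1})$ and preserves \eqref{sizes}.

Substitute $s=N\theta$ and put $U=u+(FV)\circ X^{-1}$. The substitution costs a factor $N$ for each derivative. If $j$ is large enough in terms of $K$, then the residual is at most $N^{-(K+6)C_K-1}$ in $H^{K+1}$, and $\|U\|_{C^1H^{K+4}}\le N^{K+5}$. The field $U(0)-u(0)=V(0)$ is swirl-free. It is the sum of $\mathcal E(N^{-1}\chi a_0(0)f)$ and of a mean which is $O(N^{-2})$.

\emph{Step 3: the flow and the pressure of $U$.} In this step, $\approx$ means equality up to a uniform error $N^{-1+o(1)}$. The flow of $U$ is $Y=X\circ\Psi$, where $\Psi$ is the flow of $V$. We have
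\[
\nabla V\approx\chi f'(N\theta)\,a_0\otimes k .
\]
By \eqref{sizes}, $\Psi(t,y)\approx y$, and in the tube $N\theta(\Psi(t,y))\approx N\theta(y)$. So the same formula holds for $(\nabla V)\circ\Psi$. At a fixed $y$, the product of any two of the matrices $a_0(t,y)\otimes k(y)$ vanishes, since $a_0\cdot k=0$. Duhamel's formula therefore gives
\[
\nabla\Psi\approx I+\chi f'(N\theta)\Big(\int_0^ta_0\Big)\otimes k,\qquad\nabla\dot\Psi\approx\chi f'(N\theta)\,a_0\otimes k .
\]
In particular $\|\nabla Y\|_\infty\le N^{o(1)}$. At $y_0$ the matrix $\nabla\Psi$ is $I+b\,e\otimes e^\perp$, up to this error and a matrix with range parallel to $\xi(y_0)$, which $\Pi F$ annihilates.

By \eqref{pert}, $U\approx u$, $D_tU\approx-\nabla p$, and
\[
-\nabla(D_tU)\circ X\approx(\nabla^2p)\circ X+\chi f'(N\theta)\,\varpi_0\,\zeta\otimes\zeta .
\]
By \eqref{presstube} and the hypothesis on $\h$, we have $-\Lambda^6\le\varpi_0|\zeta|^2\le2\ell\Lambda^6$. As $-\ell\le f'\le1$, the last matrix is at most $2\ell\Lambda^6I$.

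\emph{Step 4: the exact solution.} Apply Proposition \ref{correct} to $U$, with $N^{K+6}$ in place of $L$ and $J'$ in place of $J$. We obtain $u^+$, with $\|u^+\|_{CH^{J'}}+\|F^+\|_\infty\le N^C\le L^+$. Since $\nabla p^+=-\QQ(u^+\cdot\nabla u^+)$ and $\PP D_tU$ is small, $\nabla p^++D_tU$ is $O(N^{-1})$ in $H^3\subset W^{1,\infty}$.

By Step 3, the bounds on $|u|$, $|\nabla p|$, $\nabla^2p$ and $g$ deteriorate by less than $1/L$. Hence $u^+$ is $(L^+,J')$-controlled. The position, velocity and acceleration of the particle $y_0$ change by at most $N^{-1+o(1)}$. These determine $g$, the frame and its time derivative, so Step 3 also gives \eqref{center}.

The tube has volume $O(\ell^2)$. The left-hand side of \eqref{small1} is therefore at most $\Lambda^6\ell^{2/q}+N^{-1/2}$. Estimate \eqref{small2} follows from the form of $V(0)$. Finally, $U$ is a polynomial in $\alpha$, so the continuity follows from Proposition \ref{correct}.
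\end{proof}

\section{Proof of Blow-up}\label{sc:blow}

The solutions of \eqref{amp} grow when $\sigma g\,m\cdot E_2>0$. This is a Rayleigh--Taylor instability, with the swirl in the role of the density. A large wave creates a large gradient of swirl, but its shear $\Omega$ suppresses the instability. We therefore use waves whose shear vanishes at a time when they are almost parallel to $E_1$.

\begin{defin}
An $(L,J)$-controlled solution on $[0,T]$ is \emph{$(L,J)$-prepared} if there are a unit vector $e$ with $\sigma(e)\ge1/L$, a solution $b$ of \eqref{amp} and a time $t_0>0$ such that
\begin{gather*}
b(0)=0,\qquad b(t_0)=-1,\qquad b'(t_0)=0,\qquad\h\ge-1/N\ \text{ on }[0,T],\\
\varphi(t_0)=-1/\Lambda,\qquad\nu:=\varphi'(t_0)\ge1/L,\qquad T=t_0+1/(\Lambda\nu).
\end{gather*}
\end{defin}

\subsection{The inductive step}

\begin{proposition}\label{step}
For each $K\ge4$ there is $L_2(K)$ with the following property. Let $L\ge L_2(K)$, and let $u$ be $(L,J(K))$-prepared on $[0,T]$. Then there is an $(L^+,J(K+1))$-prepared solution $u^+$ on $[0,T^+]$, where $t_0<T^+<T$, which satisfies \eqref{small1} and
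\begin{gather}
\|u^+(0)-u(0)\|_{H^K}\le N^{-1}+N^{K+1}|b'(0)|,\label{incr}\\
|(b^+)'(0)|\le e^{-(\log L^+)^5},\qquad|\nabla\Gamma^+(t_0,X^+(t_0,y_0))|\ge\Lambda.\label{gain}
\end{gather}
\end{proposition}
\begin{proof}
Put $\delta=1/(\Lambda\nu)=\Lambda^{-1+o(1)}$ and $\mu=1/L$. We use the rescaled time $\tau\in[0,1]$ defined by $t=t_0+\delta\tau$. The symbol $\simeq$ means equality up to $O(\Lambda^{-1/2})$.

\emph{Step 1: the reduced equation.} On $[t_0,T]$ the functions $g$, $d$, $|m|$ and $b$ are constant up to factors $1+O(L^C/\Lambda)$, and $\Lambda\varphi=\tau-1+O(L^C/\Lambda)$ in $C^1_\tau$. Let $\alpha$ range over an interval $[\alpha_1,\alpha_2]$, whose endpoints are absolute constants chosen in Step 3. Put
\[
A=\alpha\,\frac{d\,\Lambda^2}{\delta^2\sigma g|m|}\Big|_{t=t_0}=\Lambda^{4+o(1)} .
\]
By Lemma \ref{growth}, $|b|\le L^C$ on $[0,T]$. So Proposition \ref{wave} applies to the wave $Ab$, with $J'=J(K+1)$. It gives $u^+$, with \eqref{small1} and \eqref{incr}.

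Apply Claim \ref{shear} to this wave, choosing $\beta_0$ so that $B(t_0)=\Lambda\mu$. Since $Ab(t_0)=-A$, we have
\[
\sigma^+:=\sigma(e^+)=\sigma A\,(1+O(\Lambda^{-2})).
\]
Since $\Omega(t_0)=0$, integration of \eqref{amp} gives
\[
\Omega=\frac{\delta}{\Lambda}(\sigma g|m|)(t_0)\Big(\tau-\frac{\tau^2}2+O(L^C/\Lambda)\Big).
\]
Also $\beta'=A\Omega/|m|^2+O(L^C)$. Hence $B/\Lambda=\B+O(L^C/\Lambda)$ in $C^1_\tau$, where we define
\[
\B=\mu+\frac\alpha6\tau^2(3-\tau),\qquad h=1-(1-\tau)\B .
\]

From now on $m^+$, $\varphi^+$, $\gamma^+$ refer to the direction $e^+$ in the exact solution $u^+$. The errors in \eqref{center} are negligible, because $|e^+|\le\Lambda^5$. Let $\rho=d(t_0)/|m(t_0)|$ and $\B_1=|m^+|/(\rho\Lambda)$. Claim \ref{shear} gives
\begin{equation}\label{angle}
\B_1\simeq\B,\qquad\Lambda\varphi^+\simeq h/\B\qquad\text{in }C^1_\tau,
\end{equation}
and $m^+\cdot E_2/\rho\simeq h$. Let $c$ solve \eqref{amp} for $u^+$ and $e^+$, with $c(0)=0$ and $c'(0)=1$. By Lemma \ref{growth}, $c>0$ for $t>0$. With our choice of $A$ the equation becomes $(\B_1^2c_\tau)_\tau=\alpha h_1c$, where $h_1\simeq h$. Thus $\varrho=\B_1^2c_\tau/c$ satisfies
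\begin{equation}\label{riccati}
\varrho_\tau=\alpha h_1-\varrho^2/\B_1^2 .
\end{equation}
The first inequality in \eqref{monotone} gives $\varrho\ge-C\delta\B_1^2-\B_1\partial_\tau\B_1$. Hence $\varrho\ge-C$ on $[0,1]$, and $\varrho\ge-O(\Lambda^{-1/2})$ at $\tau=0$.

\emph{Step 2: amplification.} We shall have $\alpha\ge16$, and $\B_1\ge\mu/2$ everywhere. As long as $h_1\ge1/2$, equation \eqref{riccati} gives $\varrho_\tau\ge1$ whenever $|\varrho|\le\mu/2$. So $\varrho\ge\mu/2$ from $\tau=\mu$ on, as long as $h_1\ge1/2$. On $[0,\sqrt\mu]$ we have $h_1\ge1/2$ and $\B_1\le C\mu$. Therefore $c_\tau/c\ge1/(C\mu)$ on $[\mu,\sqrt\mu]$, and
\begin{equation}\label{amplif}
c|_{\tau=\mu}\le e^{-\sqrt L/C}\,c|_{\tau=\sqrt\mu}.
\end{equation}
On $[0,\sqrt\mu]$ we also have $\varrho_\tau\le C-\varrho^2/(C\mu)^2$. This gives $\varrho\le C(\mu+\mu^2/\tau)$ whatever the initial value. Integrating $\varrho_\tau\le\alpha h_1$ afterwards, we get
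\begin{equation}\label{upper}
\varrho(\tau)\le\alpha\int_0^\tau h+o(1),\qquad\mu\le\tau\le1 .
\end{equation}
In particular $|\varrho|\le C$ on $[\mu,1]$.

\emph{Step 3: the choice of $\alpha$.} We have $h=1-\alpha G+O(\mu)$ in $C^1$, where $G=\tau^2(1-\tau)(3-\tau)/6$. The function $G$ has a single critical point in $(0,1)$, the maximum at $\tau_*=(3-\sqrt3)/2$, and $\alpha_*:=1/G(\tau_*)>16$. For $\alpha>\alpha_*$, the function $1-\alpha G$ has exactly one zero $\tau_\alpha$ in $(\tau_*,1)$, and its derivative there is positive.

Let $\Lambda^+$ and $N^+$ be the scales \eqref{scales} associated with $L^+$. Suppose that $\alpha_*<\alpha_1<\alpha_2$. By \eqref{angle}, near $\tau_\alpha$ there is a unique time $t_0^+$ at which $\varphi^+=-1/\Lambda^+$. It corresponds to $\tau=\tau_\alpha+o(1)$ and depends continuously on $\alpha$. Moreover $\nu^+=(\varphi^+)'(t_0^+)\ge\nu/C$.

Choose $\alpha_2$ so large that $\int_0^{\tau_\alpha}(1-\alpha G)<0$ for $\alpha=\alpha_2$. By \eqref{upper}, $\varrho<0$ at $t_0^+$ for this value.

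For $\alpha\in[\alpha_*,2\alpha_*]$, fix $\tau_1\in(0,\tau_*)$ with $1-\alpha G\ge3/4$ on $[0,\tau_1]$. On $[\tau_1/2,1]$ the function $\B_1$ is bounded below by an absolute constant. By Step 2, $\varrho(\tau_1/2)>0$. So \eqref{riccati} gives $\varrho(\tau_1)\ge c_1$, with an absolute $c_1>0$. On $[\tau_1,1]$,
\[
\varrho_\tau\ge-\alpha(\alpha/\alpha_*-1)-o(1)-C\varrho^2,
\]
with an absolute $C$. If $\alpha_1>\alpha_*$ is close enough to $\alpha_*$, then $\varrho>0$ on $[\tau_1,1]$ for $\alpha=\alpha_1$.

By the continuity statement in Proposition \ref{wave}, there is $\alpha\in(\alpha_1,\alpha_2)$ for which $c'(t_0^+)=0$. We fix this value.

\emph{Step 4: $u^+$ is prepared.} Put $b^+=-c/c(t_0^+)$ and $T^+=t_0^++1/(\Lambda^+\nu^+)<T$. The direction is $e^+/|e^+|$, and $\sigma^+/|e^+|\ge1/L^+$. It remains to check the sign condition. Up to a positive factor, the quantity $\h$ for $b^+$ is
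\[
-2|m^+|^2c'\gamma^++\sigma^+g^+(m^+\cdot E_1)\,c .
\]
For $\tau\in[\mu,1]$ we have $|m^+|^2c'=\rho^2\Lambda^2\varrho c/\delta$ and $|\gamma^+|\le L^C$. So the first term is at most $\Lambda^{3+o(1)}c$ in absolute value. The second term is positive and equals $\Lambda^{5+o(1)}c$. Thus $\h>0$ on this interval.

For $t\le t_0+\delta\mu$, we combine \eqref{amplif} with \eqref{monotone} for $u^+$ to obtain
\[
|b^+|+|(b^+)'|+|\h|\le(L^+)^Ce^{-\sqrt L/C}.
\]
This is smaller than $e^{-(\log L^+)^5}=e^{-(\log L)^{25}}$, and hence smaller than $1/N^+$. It proves the sign condition and the first part of \eqref{gain}. Finally, $m^+\cdot\nabla\Gamma^+=\sigma^+=\Lambda^{4+o(1)}$, while $|m^+|=\Lambda^{1+o(1)}$ on $[t_0,T]$. This proves the second part.
\end{proof}

\subsection{Starting the cascade from a given swirl}\label{start}
A wave with $b(0)=0$ starts with nonzero shear, and the given swirl is too weak to cancel this shear in a short time. We overcome this with a strong auxiliary shear, which compresses a material segment before stretching it again, as in the Orr mechanism. To keep $\h$ positive, the auxiliary shear must rotate very slowly at first and quickly later. One more wave arranges this.

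\begin{proposition}\label{first}
Under the hypotheses of Theorem \ref{main}, one can choose $y_0$, the orientation, $M$ and $T_*<\ep$ so that the following holds. There is a solution $u^{(2)}$ whose datum is within $\ep/2$ of $u_*$ in the norm $\|\cdot\|_{H^1}+\|\cdot\|_{W^{1,q}}$, and which is $(L,J(4))$-prepared, on a suitable subinterval, for every sufficiently large $L$.
\end{proposition}
\begin{proof}
\emph{Step 0: the background.} The swirl $\Gamma_*$ of $u_*$ is not constant, because $|u_*|\ge|\Gamma_*|/|\xi|$ and $1/|\xi|\notin L^2$. Choose $y_0$ with $\nabla\Gamma_*(y_0)\ne0$.

We modify $u_*$ by two fields of the form $|\xi|^{-2}\xi\times\nabla\psi$, with $\psi$ helical and compactly supported. The map $v\mapsto\Pi\Rm v$ is an isomorphism of $\xi^\perp$. So a first modification, arbitrarily small, makes $\g(0)$ and $\nabla\Gamma_*(y_0)$ linearly independent. Choose the orientation so that
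\[
s_0:=-\sigma(E_1(0))>0 .
\]
In the second modification, $\psi$ is a quadratic form in $\bar y-y_0$, cut off in a thin tube. This does not change the velocity at $y_0$, and it is arbitrarily small in $H^1\cap W^{1,q}$. We choose the quadratic form so that $E_2\cdot(\nabla u)E_1=-1$ at $(0,y_0)$.

Let $u^{(0)}$ be the solution with this datum. Choose $M$, and then $T_*<\ep$ satisfying \eqref{short}, so that $u^{(0)}$ is controlled on $[0,T_*]$ for large $L$. Put $g_0=g(0)$, $\vartheta_0=\vartheta(0)$ and $\epsilon=\frac14\sqrt{s_0g_0}$. For $\tau_c\in(1,2)$ define
\[
\lambda(\tau)=1-\frac\tau{\tau_c},\qquad\psi(\tau)=\int_1^\tau\Big(\frac{1+\epsilon}{\lambda^2}-1-\vartheta_0\Big).
\]
Fix $\tau_c$ so close to $1$ that $\psi(0)<0$. Since $\psi$ is convex and $\psi(1)=0$, we have $\psi<0$ on $[0,1)$ and $\psi'(1)>0$. Put $I=-\int_0^1\tau\psi\,d\tau>0$.

In the rest of this proof $T$ is a small parameter, $\tau=t/T$, and we work on $0\le\tau\le(1+\tau_c)/2$. The symbols $O$ and $o$ refer to $T\to0$. We apply Proposition \ref{wave} twice, with $K=4$ and $J'=J(4)$. Each time we take $L$ so large that the errors in \eqref{center} and \eqref{small1} are below $T^{100}$. In all three solutions we then have $g=g_0+O(T)$, $\vartheta=\vartheta_0+O(T)$, $d=1+O(T)$ and $d'=O(1)$.

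\emph{Step 1: the rotating wave.} Let $\beta_1=1/((1+\epsilon)\tau_cT)$. Let $e_1$ be the unit vector with initial angle $T\psi(0)-1/\beta_1=O(T)$. Let $b_1$ solve \eqref{amp} for $u^{(0)}$ and $e_1$, with $b_1(0)=0$ and $b_1'(0)=-\beta_1/(\tau_cT)$. Then $\Omega_1=b_1'(0)(1+O(T))$ and $\gamma_1=-1+O(T)$, so that $\h>0$. Adding this wave gives $u^{(1)}$.

Let $e_2$ be the unit vector in the direction of $\beta_1e_1+e_1^\perp$. In Claim \ref{shear} we have $B=\beta_1\lambda(1+O(T))$ and $B'=b_1'(0)(1+O(T))$. Hence, in the solution $u^{(1)}$,
\begin{equation}\label{second}
|m_2|=\lambda+O(T),\qquad\gamma_2=\frac{1+\epsilon}{\lambda^2}-1+O(T),\qquad\varphi_2=T\psi+O(T^2).
\end{equation}
Moreover $|\FF|+|m_2'|=O(T^{-1})$, $|\FF'|=O(T^{-2})$ and $\sigma(e_2)=-s_0+O(T)$.

\emph{Step 2: the compressing wave.} Put
\[
\Theta_0=\frac1{\pi s_0g_0IT^3},\qquad A=4\epsilon\Theta_0^2 .
\]
Let $b_2$ solve \eqref{amp} for $u^{(1)}$ and $e_2$, with $b_2(0)=0$ and $b_2'(0)=A$. Then $\Omega_2=A(1+O(T))$ and $b_2=(At/\lambda)(1+O(T))$. Both terms of $\h$ are nonnegative, because $\gamma_2\ge\epsilon/2$ and $\sigma(e_2)<0$. Adding this wave gives $u^{(2)}$.

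\emph{Step 3: the amplitude of the third wave.} For $\Theta\in[0.9\,\Theta_0,1.1\,\Theta_0]$ let $e_3=-\Theta e_2+e_2^\perp$, so that $\sigma(e_3)=s_0\Theta(1+O(T))$. In Claim \ref{shear} we now have $\beta(0)=-\Theta$ and $\beta'=A\lambda^{-2}(1+O(T))$. Since $\Theta$ is of order $T^{-3}$ and $A$ is of order $T^{-6}$, it follows that
\begin{equation}\label{phases}
\begin{aligned}
B'&=A(1+O(T)),\qquad|m_3|^2=(1+B^2)(1+O(T))&&\text{for }t\le T^2,\\
\beta&=(At/\lambda)(1+O(T))&&\text{for }t\ge T^2 .
\end{aligned}
\end{equation}

Let $c$ solve \eqref{amp} for $u^{(2)}$ and $e_3$, with $c(0)=0$. Write $\Omega=|m_3|^2c'$ and normalize by $\Omega(0)=1$. Since $|m_3|^2\ge(1+\beta^2)/C$ and $\beta'\ge A/C$, we have $|c(t)|\le CA^{-1}\sup_{[0,t]}|\Omega|$. Also $|m_3\cdot E_2|\le C(1+T|\beta|)$. Therefore
\[
|\Omega'|\le C(T+t/T^2)\sup_{[0,t]}|\Omega| .
\]
So $\Omega$ is bounded, and $\Omega=1+O(T^2)$ on $[0,T^2]$. By \eqref{phases},
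\[
c=\frac{1+O(T)}A(\arctan B+\arctan\Theta)\ \text{ for }t\le T^2,\qquad c=\frac{\pi+o(1)}A\ \text{ for }t\ge T^2 .
\]
For $t\ge T^2$ we have $m_3\cdot E_2=AtT(\psi+O(T))+O(1)$. Integrating \eqref{amp}, we find
\begin{equation}\label{return}
\Omega=1+\frac{\Theta}{\Theta_0I}\int_0^\tau\tau_1\psi(\tau_1)\,d\tau_1+o(1).
\end{equation}

\emph{Step 4: the sign of the third wave.} For the wave $-c$ we have
\[
\h=2\Omega\Big(\frac{B'}{1+B^2}-\gamma_2\Big)+\sigma(e_3)\,g\,(m_3\cdot E_1)\,c+o(1).
\]
Suppose first that $t\le T^2$. Then $\gamma_2=\epsilon+O(T)$, and the second term is $s_0g_0\Theta c\,(B+O(T))(1+O(T))$.

If $B\le\Theta_0$, then $A/(1+B^2)\ge3\epsilon$, so the first term is at least $3\epsilon$. The second term is at least $-C\Theta/A=o(1)$, because $c|B|\le2/A$ when $B\le0$.

If $B\ge\Theta_0$, then $c\ge3/A$. The second term is at least $2s_0g_0\Theta_0^2/A=8\epsilon$, while the first is at least $-3\epsilon$.

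For $t\ge T^2$ we have $|B'|/(1+B^2)\le C/(At^2)=o(1)$, so the first term is bounded. The second term is at least $\Theta t/C\ge1/(CT)$. Hence $\h>0$ on the whole interval.

\emph{Step 5: the choice of $\Theta$.} Near $\tau=1$, \eqref{second} and \eqref{phases} give $\varphi_3=T\psi+O(T^2)$ and $\varphi_3'=\psi'+O(T)$. If $\Lambda\ge T^{-2}$, there is therefore a unique time $t_0=T(1+O(T))$ near $T$ with $\varphi_3(t_0)=-1/\Lambda$. It depends continuously on $\Theta$, and $\varphi_3'(t_0)\ge\psi'(1)/2$. By \eqref{return},
\[
\Omega(t_0)=1-\Theta/\Theta_0+o(1).
\]
Fix $T$ small, and with it the solution $u^{(2)}$. For every large $L$, the intermediate value theorem gives $\Theta$ with $\Omega(t_0)=0$. The direction $e_3/|e_3|$ and the wave $-c/c(t_0)$ then satisfy all the conditions in the definition of a prepared solution.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
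Let $u_1=u^{(2)}$ be given by Proposition \ref{first}. Put $K_1=4$, take $\bar L_1\ge L_2(4)$ large, and define $\bar L_{i+1}=(\bar L_i)^+$. Let $N_i$ and $\Lambda_i$ be the scales associated with $\bar L_i$.

Suppose that $u_i$ is $(\bar L_i,J(K_i))$-prepared on $[0,T_i]$ and that $\bar L_i\ge L_2(K_i)$. Proposition \ref{step} gives a solution $u_{i+1}$ which is $(\bar L_{i+1},J(K_i+1))$-prepared on $[0,T_{i+1}]$, with $T_{i+1}<T_i$. Set $K_{i+1}=K_i+1$ if $\bar L_{i+1}\ge L_2(K_i+1)$, and $K_{i+1}=K_i$ otherwise. The induction continues, and $K_i\to\infty$.

We may assume that $L_2(K)$ is so large that $N^{K+2}\le e^{(\log L)^5}$ for $L\ge L_2(K)$. By \eqref{incr} and \eqref{gain},
\[
\|u_{i+1}(0)-u_i(0)\|_{H^{K_i}}\le2/N_i\qquad(i\ge2).
\]
For each $n$, the tail of the sequence $u_i(0)$ therefore converges in $H^n$. The limit $u_0$ belongs to $\mathcal H\cap H^\infty$, and $v=u_0-u_*$ is swirl-free. By \eqref{small1},
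\[
\|v\|_{H^1}+\|v\|_{W^{1,q}}\le\frac\ep2+\sum_i\frac1{\bar L_i}<\ep
\]
if $\bar L_1$ is large.

Let $u$ be the smooth solution with datum $u_0$, and let $T^*$ be its lifespan. Suppose that $T^*>T_j$ for some $j$. By stability and uniqueness, the solutions $u_i$, for large $i$, are then uniformly bounded in $C([0,T_i];H^3)$, and hence in $W^{1,\infty}$. This contradicts \eqref{gain}, since $\Lambda_i\to\infty$ and the particle $y_0$ stays within distance $MT_*$ of its initial position. Therefore $T^*\le\inf_jT_j<\ep$.

On every compact subinterval of $[0,T^*)$ the solutions $u_i$ converge to $u$ in $H^3$. Thus $|u|\le M$ on $[0,T^*)$. The time integral of $\|\curl u\|_{L^\infty}$ diverges by \cite{BKM}.
\end{proof}

\end{document}
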